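# The Communication Complexity of Approximate Correlated Equilibrium Is Exponential in 1/ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ganor and Karthik proved that finding an $O(N^{-3})$-approximate correlated equilibrium of a two-player $N\times N$ game takes $\Omega(N)$ bits of communication. They asked for lower bounds at larger, in particular constant, approximation error. We show that for every small constant $\varepsilon$, and down to $\varepsilon=(\log N)^{-0.49}$, the randomized communication complexity is $(\log N)^{\Theta(1/\varepsilon)}$. The lower bound is new and matches the protocol of Peng and Rubinstein. We also show that $\Omega(\sqrt N/\log N)$ bits are needed already at $\varepsilon=\Theta(1/\log^3N)$. In particular, no protocol uses $\mathrm{poly}(\log N,1/\varepsilon)$ bits.

## 1. Introduction

Alice knows $u_A:[N]^2\to[0,1]$ and Bob knows $u_B:[N]^2\to[0,1]$. A distribution $\mu$ on $[N]^2$ is an **$\varepsilon$-correlated equilibrium** ($\varepsilon$-CE) if, for every $\phi:[N]\to[N]$,
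$$\mathbb E_{\mu}[u_A(\phi(a),b)-u_A(a,b)]\le\varepsilon,\qquad \mathbb E_{\mu}[u_B(a,\phi(b))-u_B(a,b)]\le\varepsilon .$$
By averaging, the same inequalities hold for randomized $\phi$.

Ganor and Karthik [GK] call this a *rule* correlated equilibrium. They also consider a weaker *pairwise* notion, in which $\phi$ changes only one action. A pairwise $(\varepsilon/N)$-equilibrium is an $\varepsilon$-CE, so all our lower bounds hold for the pairwise notion at error $\varepsilon/N$.

Let $\mathrm{CC}(N,\varepsilon)$ be the least worst-case cost of a public-coin protocol after which, in every game, Alice outputs an $\varepsilon$-CE with probability at least $2/3$. In [GK] both players must know the output, so our lower bounds apply to that model too. Duplicating actions shows that $\mathrm{CC}$ is nondecreasing in $N$. Logarithms are base 2.

### Previous results

* Ganor and Karthik [GK], addressing a question of Babichenko and Rubinstein [BR], proved an $\Omega(N)$ lower bound for $\varepsilon\le 1/(24N^3)$. It holds for both notions and for win-lose games, meaning games with payoffs in $\{0,1\}$. They posed "gap amplification", and specifically constant $\varepsilon$, as an open problem.
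* Ko and Schvartzman [KoS] proved an $\Omega(\varepsilon^{-1/2}\log N)$ lower bound for $\Omega(1/N)<\varepsilon<1/10$.
* Peng and Rubinstein [PR, Corollary 1.5] proved the following upper bound (see also the concurrent work [DDFG]):
$$\mathrm{CC}(N,\varepsilon)\le(\log N)^{O(1/\varepsilon)}\qquad\text{for }\varepsilon\ge1/\log N.\tag{1}$$

To my knowledge, every previous communication lower bound for this problem is at most polynomial in $\log N$ and $1/\varepsilon$.

Results in related models do not decide whether (1) can be improved to $\mathrm{poly}(\log N,1/\varepsilon)$. The exponential lower bounds in [PR, DDFG] concern online learning against an adversary. Anagnostides et al. [A+] prove PPAD-hardness and query lower bounds for concave games, for equilibria with a prescribed support bound and an error that is small in terms of that bound. Support size is no obstacle here: in the relevant range the worst case is $\Theta(\log^2N/\varepsilon^4)$ [SJFR].

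### New results

**Theorem 1.** Fix $0<\beta<1/2$. For all sufficiently large $N$ and all $\varepsilon$ with $(\log N)^{-1/2+\beta}\le\varepsilon\le1/40000$,
$$\mathrm{CC}(N,\varepsilon)\ge(\log N)^{\beta/(160000\,\varepsilon)}.$$
Together with (1), this gives $\mathrm{CC}(N,\varepsilon)=(\log N)^{\Theta(1/\varepsilon)}$ in this range.

**Theorem 2.** For $\varepsilon\le 1/(20000\log^3N)$, we have $\mathrm{CC}(N,\varepsilon)=\Omega(\sqrt N/\log N)$.

Theorem 1 settles the constant-error question of [GK] up to the constant in the exponent. Theorem 2 extends polynomial hardness from inverse polynomial error to inverse polylogarithmic error. Only the power of the logarithm in that error can be improved, since (1) is $N^{o(1)}$ for $\varepsilon=\omega(\log\log N/\log N)$.

For small error, a separate and more elementary argument strengthens the theorem of [GK] directly.

**Theorem 3.**

(a) For $\varepsilon\le1/(1000\sqrt N)$, finding an $\varepsilon$-CE takes $\Omega(N)$ bits, even in win-lose games.

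(b) For $\varepsilon\le1/N$, we have $\mathrm{CC}(N,\varepsilon)=\Omega(N\log N)$.

The games in Theorems 1, 2 and 3(b) have payoffs in $[0,1]$, as in (1). They are not win-lose games.

### Proof idea and credit

The players' inputs hide a path with $M^D$ vertices whose end is hard to find. Each player names a time on the path and exhibits some checkpoints as evidence.

Being provably behind the opponent costs 1. Being ahead costs a small amount, determined by the highest base-$M$ digit in which the two times differ. A player who exhibits a false checkpoint can retreat to just before it, which reduces this cost at no added risk. A player who is provably behind gains by jumping to the end. The cost of being ahead takes only $D+2$ values, so error about $1/D$ controls a path of length about $M^D$.

Several ingredients come from earlier work.

* The path problem is a communication version of Sink-of-Verifiable-Line [AKV, BPR]. Its lower bound follows the symmetrization method of Göös and Pitassi [GP]; see [GR, BDN] for related applications.
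* Placing pieces of the inputs inside actions is an idea from [RW, BR].
* The checkpoints resemble those of Bennett [Ben].
* Payoffs graded by depth in a tree appear in the online lower bounds of [PR, DDFG].

The main new ingredient is the game of Section 4 and its analysis. The lower bounds in Theorems 1 and 2 use only the following external result.

**Unique disjointness** [KaS, Raz]. Alice and Bob hold $x,y\in\{0,1\}^m$, and at most one index $i$ has $x_i=y_i=1$. Deciding whether such an index exists, with public coins and error $1/3$, takes $\Omega(m)$ bits.

## 2. Finding the end of a line

Fix integers $T\ge1$ and $k\ge2$. Define a directed graph whose vertex set $V$ has layers
$$V_0=\{(0,0^k)\},\qquad V_t=\{t\}\times\{0,1\}^k\quad(1\le t\le T).$$
For $1\le t\le T$, a vertex $(t-1,w)$ has two successors, $(t,w)$ and $(t,w\oplus e_i)$. Here $e_i$ is the $i$th unit vector, and $i\in[k]$ satisfies $i\equiv t\pmod k$. A *line* is a path $r_0,\dots,r_T$ with $r_t\in V_t$.

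In the problem $\mathrm{Line}(T,k)$, Alice holds $X:V\to\{0,1,2\}$ and Bob holds $Y:V\to\{0,1,2\}$. They are promised that the *agreement set* $\{v:X(v)=Y(v)\}$ is a line. Alice must output its end $r_T$.

**Lemma 4.** Let $m=\min\{\lfloor T/k\rfloor,2^{k-2}\}$. If a protocol of cost $C$ solves $\mathrm{Line}(T,k)$ with probability at least $3/5$, then $C+1=\Omega(m)$.

*Proof.* Assume $m\ge1$. By truncating the protocol, we may assume it uses at most $C$ bits on inputs that violate the promise as well.

Choose distinct $\Delta_1,\dots,\Delta_m\in\{0,1\}^k$ whose first and last bits are 1. Define offsets $o_j(t)\in\{0,1\}^k$ as follows.

* If $t\le(j-1)k$, then $o_j(t)=0$.
* If $t=(j-1)k+i$ with $1\le i<k$, then $o_j(t)$ is the first $i$ bits of $\Delta_j$ followed by zeros.
* If $t\ge jk$, then $o_j(t)=\Delta_j$.

For a line $L=\{(t,w_t)\}_t$, put $L^j=\{(t,w_t\oplus o_j(t))\}_t$. This is a line with a different end, and $(L^j)^j=L$. The set $B_j=L^j\setminus L$ consists of the vertices of $L^j$ in layers $t>(j-1)k$.

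The sets $B_1,\dots,B_m$ are pairwise disjoint. Indeed, if $i<j$ and $t>(j-1)k$, then $o_i(t)=\Delta_i$, whereas $o_j(t)$ either ends in 0 or equals $\Delta_j$.

Given a unique disjointness instance $(x,y)$, the players publicly draw a uniform line $L$ and an independent uniform permutation $\pi$ of $[m]$. They assign symbols to vertices as follows.

* On $L$, both use 0.
* On $B_{\pi(i)}$, Alice uses 0 if $x_i=1$ and uses 1 otherwise. Bob uses 0 if $y_i=1$ and uses 2 otherwise.
* Elsewhere, Alice uses 1 and Bob uses 2.

At each vertex they then apply an independent, public, uniform permutation of $\{0,1,2\}$ to both symbols. The result $(X,Y)$ is uniform among all pairs with a certain agreement set. That set is $L$ if $x$ and $y$ are disjoint, and $L\cup L^{\pi(i)}$ if they intersect at $i$.

The players run the protocol on $(X,Y)$ with fresh coins, and Alice announces whether its output is the end of $L$. For disjoint inputs, this happens with probability at least $3/5$.

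For intersecting inputs, $j=\pi(i)$ is uniform and independent of $L$. The map $(L,j)\mapsto(L^j,j)$ preserves the uniform distribution and the agreement set, and it exchanges the two ends. The protocol is therefore equally likely to output the end of $L$ and the end of $L^j$. Each has probability at most $1/2$.

A constant number of repetitions now solves unique disjointness. ∎

## 3. Checkpoints

Fix integers $M\ge2$ and $D\ge1$, and let $T=M^D-1$. A *time* is an element of $\{0,\dots,T\}$. An *$h$-block* is an integer interval $[jM^h,(j+1)M^h)$. Let $d(s,t)\in\{0,\dots,D\}$ be the least $h$ such that $s$ and $t$ lie in the same $h$-block.

For $s<t$, define
$$\kappa(s,t)=\text{the least multiple of }M^{d(s,t)-1}\text{ greater than }s.$$
Then $s<\kappa(s,t)\le t$. Also put $\kappa(t,t)=t$. Define the *checkpoints* of $t$ and the *lead* of $t$ over $s$ by
$$C(t)=\{\kappa(s,t):0\le s\le t\},\qquad 
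\lambda(t,s)=\begin{cases}0&t<s,\\ 1+d(s,t)&t\ge s.\end{cases}$$
The lead is at most $D+1$. It is nondecreasing in $t$ because blocks are intervals.

**Lemma 5.**

(a) $|C(t)|\le MD$.

(b) If $s\le t$ and $t'<\kappa(s,t)$, then $\lambda(t',s)\le\lambda(t,s)-1$.

(c) Let $\tau\in C(t)$ with $\tau\ge1$, and let $s\ge\tau-1$. Then either $\kappa(\tau-1,s)\in\{\tau-1,\tau\}$, or else $s>t$ and $\kappa(\tau-1,s)=\kappa(t,s)$.

*Proof.* We have $C(0)=\{0\}$. For $t\ge1$ we have $\kappa(t,t)=\kappa(t-1,t)$, so every checkpoint of $t$ equals $\kappa(s_0,t)$ for some $s_0<t$.

(a) If $d(s_0,t)=h$, then $\kappa(s_0,t)$ is one of the $M$ multiples of $M^{h-1}$ in the $h$-block of $t$. There are $D$ possible values of $h$.

(b) If $t'<s$, then $\lambda(t',s)=0$ and $\lambda(t,s)\ge1$. Otherwise $s\le t'<\kappa(s,t)$. In that case $s<t$, and $s$ and $t'$ share a $(d(s,t)-1)$-block.

(c) Write $\tau=\kappa(s_0,t)$ with $s_0<t$, and put $h=d(s_0,t)$. Then $M^{h-1}$ divides $\tau$, and $\tau-1$, $\tau$, $t$ lie in one $h$-block $B$. There are three cases.

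* If $s=\tau-1$, then $\kappa(\tau-1,s)=\tau-1$.
* If $s\ge\tau$ and $s\in B$, then $d(\tau-1,s)=h$, so $\kappa(\tau-1,s)=\tau$.
* If $s\notin B$, then $s>t$ and $d(\tau-1,s)=d(t,s)=h'$ for some $h'>h$. Since $\tau-1$ and $t$ share an $(h'-1)$-block, $\kappa(\tau-1,s)=\kappa(t,s)$. ∎

## 4. The undercutting game

In this section payoffs may depend directly on the line. Section 5 implements them using the private inputs.

Fix a line $r_0,\dots,r_T$. Call its vertices *true* and all other vertices *false*. Layer 0 has no false vertex. Fix an integer $g$ with $1\le g\le MD$, and set
$$p=\frac{g}{MD},\qquad \alpha=\frac{p}{40D}.$$

A *position* is a pair $a=(t_a,S_a)$. Here $t_a$ is a time, and $S_a$ is a set of at most $g$ vertices from distinct layers, all with indices in $C(t_a)$. We say that $a$ *shows* the vertices in $S_a$.

For positions $a$ and $b$, let $K(a,b)$ be 1 if at least one of the following holds, and 0 otherwise. When $K(a,b)=1$ we say that $a$ is *caught* by $b$.

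* **(K1)** $t_a\le t_b$, $t_a<T$, and $b$ shows the true vertex of layer $\kappa(t_a,t_b)$.
* **(K2)** For some $\tau\ge 1$, $a$ shows a false vertex of layer $\tau$, and $b$ shows $r_{\tau-1}$ or $r_\tau$.

Let $I(a,b)$ be 1 if $t_a\ge t_b$ and $a$ shows some vertex, true or false, of layer $\kappa(t_b,t_a)$. Otherwise let it be 0.

The loss of a player at $a$ whose opponent is at $b$ is
$$\ell(a,b)=K(a,b)+\alpha\,\lambda(t_a,t_b)-\frac\alpha2\,I(a,b)\ \in[-1,2].$$

**Lemma 6.** Let $\delta=p\alpha/48$. Let $\nu$ be a distribution on pairs of positions that is invariant under $(a,b)\mapsto(b,a)$. Suppose that every map $\phi$ from positions to positions satisfies
$$\mathbb E_\nu[\ell(a,b)-\ell(\phi(a),b)]\le\delta.\tag{2}$$
Then $\Pr_\nu[a\text{ shows }r_T]\ge p/8$.

*Proof.* Define
$$\begin{aligned}
P&=\Pr[I(a,b)=1],\qquad Q=\Pr[K(a,b)=1],\qquad Z=\Pr[a\text{ shows }r_T],\\
F&=\Pr[t_a\ge t_b\text{ and }a\text{ shows a false vertex of layer }\kappa(t_b,t_a)].
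\end{aligned}$$

Suppose that $I(a,b)=1$ and that the vertex $a$ shows in layer $\kappa(t_b,t_a)$ is true. If $t_b<T$, then $b$ is caught by $a$ through (K1). If $t_b=T$, then that vertex is $r_T$. By symmetry of $\nu$,
$$P\le F+Q+Z.\tag{3}$$
We now apply (2) to three deviations. It holds for randomized deviations by averaging.

**Refresh.** Keep the time $t_a$. Choose a uniform subset of $C(t_a)$ of size $\min\{g,|C(t_a)|\}$, and show the true vertices of those layers.

The lead is unchanged. The term $K$ does not increase, because (K1) depends on $a$ only through $t_a$ and (K2) now fails. Whenever $t_a\ge t_b$, the new value of $I$ is 1 with probability at least $p$, by Lemma 5(a). Symmetry gives $\Pr[t_a\ge t_b]\ge1/2$. Hence $\frac\alpha2(\frac p2-P)\le\delta$, that is,
$$P\ge\frac p2-\frac{2\delta}{\alpha}.\tag{4}$$

**Jump.** Replace every position by $(T,\emptyset)$. This position is never caught, so its loss is at most $\alpha(D+1)$. The original loss is at least $K(a,b)-\alpha/2$. Therefore
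$$Q\le\delta+\alpha\left(D+\tfrac32\right)\le\delta+\frac p{16}.\tag{5}$$

**Retreat.** If $a$ shows no false vertex, leave it unchanged. Otherwise let $\tau$ be the first layer in which $a$ shows a false vertex, and replace $a$ by $a'=(\tau-1,\emptyset)$. Note that $\tau\in C(t_a)$ and $1\le\tau\le t_a$.

We claim that $K(a',b)\le K(a,b)$ for every $b$. If $a'$ is caught, it is caught through (K1). Thus $t_b\ge\tau-1$, and $b$ shows the true vertex of layer $\kappa(\tau-1,t_b)$. Lemma 5(c) leaves two possibilities.

* That vertex is $r_{\tau-1}$ or $r_\tau$. Then $a$ is caught through (K2).
* We have $t_b>t_a$, and that layer is $\kappa(t_a,t_b)$. Then $a$ is caught through (K1).

This proves the claim.

The lead never increases, since $\tau-1<t_a$. On the event defining $F$, we have $\tau-1<\kappa(t_b,t_a)$, so the lead drops by at least 1 by Lemma 5(b). The last term of the loss increases by at most $\frac\alpha2I(a,b)$. Hence $\alpha F-\frac\alpha2P\le\delta$, that is,
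$$F\le\frac P2+\frac\delta\alpha.\tag{6}$$

Combining (3)–(6) and using $\alpha\le1$,
$$Z\ \ge\ \frac P2-\frac\delta\alpha-Q\ \ge\ \frac p4-\frac{3\delta}\alpha-\frac p{16}\ =\ \frac p8.\qquad∎$$

## 5. The reduction

**Theorem 7.** There are absolute constants $c_1,c_2>0$ with the following property. Let $M,k\ge2$, $D\ge1$ and $1\le g\le MD$ be integers, and put $p=g/(MD)$. If
$$N\ge M^D\,(1+27MD\,2^k)^g\qquad\text{and}\qquad\varepsilon\le\frac{p^2}{40000\,D},$$
then
$$\mathrm{CC}(N,\varepsilon)\ge c_1\min\left\{\left\lfloor\frac{M^D-1}{k}\right\rfloor,\,2^{k-2}\right\}-\frac{c_2k}{p}.$$

*Proof.* Let $(X,Y)$ be an instance of $\mathrm{Line}(T,k)$ with $T=M^D-1$. The players construct a game without communicating.

**Actions.** An action is a position together with *tags*. For each shown vertex $v$, the tags give one symbol in $\{0,1,2\}$ for $v$ and one for each successor of $v$. There are at most 27 choices of tags per shown vertex. By Lemma 5(a), each player has at most $M^D(1+27MD\,2^k)^g\le N$ actions.

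An action of Alice is *honest* if all its tags are the corresponding values of $X$. Honesty for Bob is defined using $Y$. Each player has exactly one honest action at each position.

**Payoffs.** Alice's loss for a dishonest action is 3. For an honest action $a$ against an action $b$, she uses the formula for $\ell$. The terms $\lambda$ and $I$ do not depend on the line. To compute $K$, she proceeds as follows.

* She *accepts* a vertex $v$ shown by $b$ if its own tag equals $X(v)$.
* She *learns* every accepted vertex $v$. She also learns each successor $v'$ of an accepted $v$ whose tag, among those attached to $v$, equals $X(v')$.
* She evaluates (K1) with "an accepted vertex" in place of "the true vertex".
* She declares that (K2) holds if $a$ shows a vertex and she has learned a different vertex of the same layer.

Her payoff is $(3-\text{loss})/4\in[0,1]$, which depends only on $X$ and the two actions. Bob's payoff is defined symmetrically from $Y$.

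Suppose $b$ is honest. Then Alice accepts exactly the true vertices shown by $b$. From an accepted $r_\tau$ she learns exactly $r_\tau$ and, if $\tau<T$, also $r_{\tau+1}$. The same holds for Bob when $a$ is honest. So on honest pairs the two losses are exactly $\ell(a,b)$ and $\ell(b,a)$. Against any action, an honest action has loss in $[-1,2]$.

**An equilibrium reveals the end of the line.** Let $\mu$ be an $\varepsilon$-CE. No deviation reduces a player's expected loss by more than $4\varepsilon$. Replacing a dishonest action by an honest one reduces the loss by at least 1. Hence each player is dishonest with probability at most $4\varepsilon$. The event $\mathcal H$ that both are honest has probability at least $1-8\varepsilon\ge4/5$.

Given a map $\phi$ on positions, let Alice apply it to her honest actions, with honest tags on the result, and leave her other actions unchanged. Pairs on which Bob is dishonest contribute at least $-3\cdot4\varepsilon$ to her expected reduction in loss. Therefore
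$$\mathbb E_\mu[\ell(a,b)-\ell(\phi(a),b)\mid\mathcal H]\le\frac{4\varepsilon+12\varepsilon}{4/5}=20\varepsilon\le\frac{p^2}{1920D}=\delta.$$
The corresponding inequality holds for Bob.

Draw a pair from $\mu$ conditioned on $\mathcal H$, discard the tags, and exchange the two positions with probability $1/2$. The resulting distribution $\nu$ satisfies the hypotheses of Lemma 6. So under $\mu$, at least one of the two actions shows $r_T$ with probability at least $\frac45\cdot\frac p8=\frac p{10}$.

**Decoding.** The players run the equilibrium protocol. Alice draws $\lceil30/p\rceil$ independent pairs from her output distribution and sends Bob every layer-$T$ vertex $v$ that they show. There are at most two such vertices per pair. Bob replies with the values $Y(v)$, and Alice outputs a vertex with $X(v)=Y(v)$ if there is one.

This uses $O(k/p)$ additional bits and finds $r_T$ with probability at least $\frac23(1-e^{-3})>\frac35$. Lemma 4 completes the proof. ∎

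## 6. Proofs of the main theorems

**Proof of Theorem 1.** Put $n=\log N$ and choose
$$D=\left\lfloor\frac1{40000\,\varepsilon}\right\rfloor,\qquad M=\lceil n^\beta\rceil,\qquad g=MD,\qquad k=\lceil D\log M\rceil+2.$$
Then $p=1$ and $\varepsilon\le1/(40000D)$. Also $1\le D\le n^{1/2-\beta}$ and $D\ge1/(80000\varepsilon)$.

The logarithm of the number of actions required by Theorem 7 is
$$O(MD^2\log M)=O(n^{1-\beta}\log n),$$
which is at most $n$ for large $N$. Since $2^{k-2}\ge M^D$, that theorem gives
$$\mathrm{CC}(N,\varepsilon)\ge c_1\lfloor(M^D-1)/k\rfloor-c_2k.$$
Here $k=O(\log M^D)$, and $M^D\ge n^\beta$ tends to infinity uniformly in $\varepsilon$. So for large $N$,
$$\mathrm{CC}(N,\varepsilon)\ge M^{D/2}\ge n^{\beta/(160000\,\varepsilon)}.\qquad∎$$

**Proof of Theorem 2.** Let $D$ be the largest integer with $109\cdot4^D\le N$, and choose
$$M=2,\qquad g=1,\qquad k=D-\lfloor\log D\rfloor.$$
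Then $2^D/D\le2^k\le2^{D+1}/D$. The required number of actions is at most $2^D(1+108\cdot2^D)\le N$.

Since $p=1/(2D)$ and $D\le\frac12\log N$,
$$\frac{p^2}{40000D}=\frac1{160000D^3}\ge\frac1{20000\log^3N}.$$
Theorem 7 gives $\mathrm{CC}(N,\varepsilon)\ge\Omega(2^D/D)-O(D^2)=\Omega(\sqrt N/\log N)$. ∎

**Remark (sampling is also hard).** Suppose that each player only outputs one action, and that the law of the output pair must be an $\varepsilon$-CE. Running such a protocol $\lceil30/p\rceil$ times supplies the samples for the decoding step, with each player announcing the layer-$T$ vertices in their own actions. The bound of Theorem 7 therefore survives with a loss of a factor $O(1/p)$. This factor is constant in Theorem 1 and $O(\log N)$ in Theorem 2.

### A consequence for online learning

In round $i$, a learner picks a distribution $x_i$ on $[N]$. An adversary who has seen $x_1,\dots,x_i$ then reveals a reward vector $f_i\in[0,1]^N$. The average swap regret after $R$ rounds is
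$$\max_\phi\frac1R\sum_{i=1}^R\sum_a x_i(a)\bigl(f_i(\phi(a))-f_i(a)\bigr).$$
For constant $\varepsilon$ and large $N$, [PR] shows that $(\log N)^{O(1/\varepsilon)}$ rounds suffice to reach average swap regret $\varepsilon$. It also shows that $2^{\Omega(1/\varepsilon)}$ rounds are necessary, even against an oblivious adversary. Against the adaptive adversary just described, the upper bound is the right one.

**Corollary 8.** For every sufficiently small constant $\varepsilon$ and all large $N$, a learner that guarantees expected average swap regret at most $\varepsilon$ after $R$ rounds must have $R\ge(\log N)^{\Omega(1/\varepsilon)}$.

*Proof.* Alice runs the learner. In round $i$ she sends $O(\varepsilon^{-2}\log N)$ independent samples from $x_i$. Bob returns a best response $b_i$ to their empirical distribution, and Alice sets $f_i=u_A(\cdot,b_i)$. By Hoeffding's inequality and a union bound, the expected suboptimality of $b_i$ against $x_i$ is at most $\varepsilon$.

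Alice outputs the law of $(a,b_i)$, where $i$ is uniform in $[R]$ and $a\sim x_i$. Each player's largest deviation gain is nonnegative and has expectation at most $\varepsilon$. By Markov's inequality, the output is a $6\varepsilon$-CE with probability at least $2/3$. The cost is $O(R\,\varepsilon^{-2}\log^2N)$ bits, so Theorem 1 gives the claim. ∎

## 7. Small error: proof of Theorem 3

Here we force the equilibrium to encode Bob's input, in the spirit of Hart and Mansour [HM]. Suppose Alice has no input and must identify, with probability $2/3$, which of $W$ possible inputs Bob holds. For each fixing of the coins, a protocol of cost $C$ has at most $2^C$ outputs. Hence $C\ge\log(2W/3)$.

Let $n=4^q$ be the largest power of 4 with $2n\le N$, and assume $n\ge4$. Let $H=(J_4-2I_4)^{\otimes q}$, where $J_4$ is the all-ones matrix. Then $H$ is a symmetric $\pm1$ matrix, $H^2=nI_n$, and every row sums to $\sqrt n$. In particular, $\|Hw\|_\infty\ge\|w\|_2$ for every vector $w$.

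**(a)** Bob holds $z\in\{0,1\}^n$. Alice's actions are $(i,\sigma)\in[n]\times\{\pm1\}$, and Bob's are $(j,c)\in[n]\times\{0,1\}$. Define the win-lose game
$$u_A=\frac{1+\sigma H_{ij}}2,\qquad u_B=\mathbf 1[c=z_j]\,(1-u_A).$$

Let $U_z$ be the uniform distribution on $\{(j,z_j):j\in[n]\}$. Against any action of Alice, it earns Bob at least $(1-n^{-1/2})/2\ge1/4$. Actions with $c\ne z_j$ earn 0, so they have total probability at most $4\varepsilon$ in any $\varepsilon$-CE.

Let $y$ be the distribution of $j$ in such an equilibrium. Alice's best fixed action earns $(1+\|Hy\|_\infty)/2\ge(1+\|y\|_2)/2$. Since $u_A+u_B\le1$,
$$1\ge\frac{1+\|y\|_2}2+\frac{1-n^{-1/2}}2-2\varepsilon.$$
Thus $\|y\|_2\le n^{-1/2}+4\varepsilon\le1.004\,n^{-1/2}$. By Cauchy–Schwarz, the $\ell_1$ distance from $y$ to the uniform distribution is at most $\sqrt{n\|y\|_2^2-1}<0.1$. Bob's marginal is therefore within $\ell_1$ distance $0.1+8\varepsilon<1/4$ of $U_z$.

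Restrict $z$ to a binary code with $2^{\Omega(n)}$ words and minimum distance at least $n/4$, which exists by the greedy Gilbert–Varshamov argument. The corresponding distributions $U_z$ are at pairwise $\ell_1$ distance at least $1/2$. So Alice recovers $z$ from the equilibrium, which takes $\Omega(n)=\Omega(N)$ bits.

**(b)** We may take $\varepsilon=1/N$. Bob holds a distribution $\pi$ on $[n]$. Alice's actions are $i\in[n]$, and Bob's are $(j,\sigma)\in[n]\times\{\pm1\}$. Define
$$u_A=\frac12-\frac{\sigma H_{ij}}4,\qquad u_B=\frac12+\frac{\sigma\,(H_{ij}-(H\pi)_j)}4.$$

Let $x$ be Alice's marginal in an $\varepsilon$-CE. If she switches to an independent sample from $\pi$, she gains exactly $\mathbb E u_B-\frac12$. Hence $\mathbb Eu_B\le\frac12+\varepsilon$. Bob's best fixed action earns $\frac12+\frac14\|H(x-\pi)\|_\infty$. It follows that $\|x-\pi\|_2\le8\varepsilon$, and so $\|x-\pi\|_1\le8\varepsilon\sqrt n$.

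Put $\rho=16\varepsilon\sqrt n$. Choose a maximal subset of
$$\Bigl\{w\in\mathbb R_{\ge0}^{n-1}:\sum_i w_i\le1\Bigr\}$$
with pairwise $\ell_1$ distances greater than $\rho$. The $\ell_1$ balls of radius $\rho$ around its points cover this simplex. Each ball has $(2\rho)^{n-1}$ times the volume of the simplex, so the subset has at least $(2\rho)^{-(n-1)}=2^{\Omega(N\log N)}$ points.

Complete these points to distributions on $[n]$, and restrict $\pi$ to them. Then $x$ determines $\pi$, so $\Omega(N\log N)$ bits are needed. ∎

## 8. What remains open

The exact complexity for $\varepsilon$ below $(\log N)^{-1/2}$ is not determined here. In particular, I do not know whether Theorem 2 can be raised to $N^{1-o(1)}$ at inverse polylogarithmic error. Nor do I know whether $N^{1+\Omega(1)}$ bits are needed at inverse polynomial error.
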